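# Positive harmonic functions and handle addition for minimal surfaces

Claude

*Autonomous unpublished manuscript*

1. Introduction
2. Background, notation and a plan of the argument
3. The geometry of harmonic pairs
4. The space of polygons
5. The gradient of $W$
6. Regeneration
7. Nonexistence
8. References

## 1. Introduction

This paper constructs the Costa towers of Weber and Wolf [WW] by minimizing one function of finitely many real variables. The main tools are Green's formula and the maximum principle. We use no Teichmüller theory, extremal length, monodromy, or induction on the genus.

The same approach shows that the main theorem of [WW] cannot be proved at its stated strength: **for the surfaces defined there, its existence claim is false when the number of handles is large compared with the number of ends.**

### 1.1. The surfaces

A surface of type $\mathrm{DH}_{m,n}$ is a complete minimal surface with the Weierstrass data prescribed in [WW], which we recall in §2.1. It has genus $m+n+1$, two catenoid ends, $2m+1$ horizontal planar ends and $2n+1$ points with vertical normal. It is embedded outside a compact set. The type $\mathrm{DH}_{0,0}$ is that of Costa's surface [Cos], and the types $\mathrm{DH}_{m,m}$ are the Costa towers.

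**Theorem A.** *For each odd $g$ there is a complete minimal surface of genus $g$, embedded outside a compact set, with $g$ horizontal planar ends and two catenoid ends. Its symmetry group has order eight. It is generated by the reflections in two orthogonal vertical planes and a half-turn about a horizontal line.*

**Theorem B.**

(i) *If $m\ge1$ and $n\in\{m,m+1\}$, there is a surface of type $\mathrm{DH}_{m,n}$ with the symmetry group of Theorem A.*

(ii) *If $n<m$, there is no surface of type $\mathrm{DH}_{m,n}$.*

(iii) *For every $m$ there is an $n_0(m)$ such that no surface of type $\mathrm{DH}_{m,n}$ exists for $n>n_0(m)$.*

Weber and Wolf state Theorem A, part (ii), and existence for all $n\ge m\ge1$. We recover the first two in full, but only two diagonals of the third, which (iii) contradicts. The range $m+2\le n\le n_0(m)$ is not decided here.

Like (ii), part (iii) concerns the Weierstrass data treated in [WW]. It says nothing about surfaces with the same genus, ends and symmetries but a different arrangement of special points. We have not located the step at which the induction in [WW] fails. A reader who wishes to check only (iii) needs §§2.1, 2.2, 3.1, 3.2 and 7.2.

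### 1.2. The proof

The two vertical planes cut the surface into four disks. On one of them, the horizontal coordinates $u,v$ are *positive* harmonic functions with complementary Dirichlet and Neumann conditions. Such a pair exists on every conformal polygon and has no periods, so only conformality has to be arranged. We obtain it at the minimum of a renormalized energy $W$. A single comparison with holomorphic functions gives both the properness of $W$ and part (ii).

We know of no proof for arbitrary $m$ other than that of [WW]. For the related Chen–Gackstatter surfaces there are arguments working directly with the period integrals [Sa], [BBFK].

Several of our ideas are borrowed.

- Obtaining conformality by varying the conformal structure goes back to Douglas and Courant [Cou].
- The two-stage extremal problem is modelled on eigenvalue optimization [FS], especially its version for reflection surfaces [KKMS]. Holomorphic test functions are Hersch's device [He].
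- Opening a handle at the central vertex is taken from [WW].
- Lemma 7.2.1 is a Pohozaev identity for the half-Laplacian; compare [RS].
- The coordinates of §7.2 and the Poisson representation of $u,v$ also appear in Bi's work on Scherk's surfaces [Bi]. Estimates by partial fractions like those in Lemma 7.2.2 appear in [BBFK].

No result of these papers is used in the proofs.

## 2. Background, notation and a plan of the argument

### 2.1. Minimal surfaces

Put $M=2m+1$, $N=2n+1$ and $s_k=(-1)^{k+1}$. A *polygon* is the upper half-plane $\mathbb H$, with coordinate $t$, together with the vertices

$$C_1=0,\qquad H_k=a_k,\qquad C_2=\infty,\qquad P_j=-b_j,$$

where $0<a_1<\dots<a_N$ and $0<b_1<\dots<b_M$. The vertices $C_1,C_2,P_j$ are the *ends*. The polygon is *symmetric* if $t\mapsto1/\bar t$ preserves its vertex set.

Color the edges alternately black and white, with $(a_N,\infty)$ black. Then the edge to the right of $H_k$, or of $P_k$, is black exactly when $s_k=1$. The edge to the right of $0$ is white.

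Let $\mathcal R$ be the double cover of the sphere branched at the vertices. It has genus $m+n+1$. On $\mathcal R$ consider

$$G=\rho\,t^{1/2}\prod_{k=1}^N(t-a_k)^{s_k/2}\prod_{j=1}^M(t+b_j)^{-3s_j/2},\qquad dh=\frac{dt}{t},\qquad \rho>0. \tag{2.1}$$

On $\overline{\mathbb H}$ we take arguments in $[0,\pi]$, so that $G$ is real on black edges and imaginary on white ones.

**Definition 2.1.1.** A *surface of type* $\mathrm{DH}_{m,n}$ is, up to similarity, a map

$$(u,v,x_3)=\operatorname{Re}\int\Big(\tfrac12(G^{-1}-G),\ \tfrac1{2i}(G^{-1}+G),\ 1\Big)\,dh \tag{2.2}$$

that comes from a symmetric polygon and is single-valued on $\mathcal R$ minus the ends.

These are the divisors of [WW, §§3.4, 3.7, 4.4]. The normalizations cost nothing: a constant factor in $dh$ must be real for the vertical period to vanish, and changing $\arg\rho$ rotates the surface.

The metric $(|G|+|G|^{-1})|dh|$ is regular away from the ends, and the normal is vertical exactly at the $H_k$. At each end the forms in (2.2) have highest pole order two, and $G$ is $0$ or $\infty$. Such an end is a graph over the exterior of a horizontal disk. It is catenoidal if $dh$ has a simple pole and planar if $dh$ is holomorphic [HK].

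Since $x_3=\log|t|$, one catenoid end goes up, the other goes down, and the planar ends have the distinct heights $\log b_j$. So the surface is complete and embedded outside a compact set.

### 2.2. A mixed boundary problem

At a vertex $q$ we use the coordinate $\zeta=t-q$, or $\zeta=-1/t$ if $q=\infty$, and put $r=|\zeta|$.

A *black function* is a harmonic function on $\mathbb H$ that has zero normal derivative on black edges, vanishes on white edges, and grows at most like a power of $1/r$ at each vertex. We say that it *lives* on the black edges. White functions are defined by exchanging the colors, and everything in this subsection applies to them too.

By reflection, a black function has at each vertex an expansion

$$u=\sum_{\nu\in\mathbb Z+1/2}u_\nu(q)\,r^\nu\cos\nu\theta=\operatorname{Re}\sum_\nu u_\nu(q)\,(s\zeta)^\nu \tag{2.3}$$

with finitely many negative powers. Here $\theta\in[0,\pi]$ is measured from the edge on which $u$ lives, and $s=\pm1$ is the sign of $\zeta$ on that edge. In particular,

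$$\frac2\pi\int_0^\pi u\cos\frac\theta2\,d\theta=u_{-1/2}\,r^{-1/2}+u_{1/2}\,r^{1/2}. \tag{2.4}$$

For two black functions, Green's formula on $\mathbb H$ minus small half-disks gives

$$\sum_q\sum_\nu \nu\,\tilde u_\nu(q)\,u_{-\nu}(q)=0. \tag{2.5}$$

Call $u$ *simple* if $u_\nu=0$ for $\nu<-1/2$ at every vertex. Then $u_{-1/2}(q)$ is its *charge* at $q$.

**Lemma 2.2.1.** *For each real vector $c=(c_q)$ there is exactly one simple black function $u[c]$ with charges $c$. It depends smoothly on the vertices. If $c\ge0$ and $c\neq0$, it is positive on $\mathbb H$ and on the black edges, and $u[c]_{1/2}(q)>0$ wherever $c_q=0$.*

*Proof.* A simple function with nonnegative charges has nonnegative lower limit at every vertex. It has no negative minimum in $\mathbb H$ or, by reflection, on a black edge. So it is nonnegative, which also gives uniqueness. The strong maximum principle and (2.4) give the strict inequalities.

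For existence, let there be $2g+2$ vertices. Put $Y^2=\pm\prod_{q\ne\infty}(t-q)$, with $Y$ real on black edges. For a real polynomial $Q$ of degree at most $3g+1$, consider $\operatorname{Re}\int QY^{-3}dt$, integrated from a point of a white edge. This function is $O(r^{-1/2})$ at each vertex, has zero normal derivative on black edges, and is constant on each white edge.

Making the other $g$ constants vanish and prescribing the charges gives $3g+2$ linear equations for the $3g+2$ coefficients of $Q$. By uniqueness the system is nonsingular. Its coefficients are smooth in the vertices. ∎

Write $v[c]$ for the white function with charges $c$, and $e_q$ for the unit charge at $q$.

**Lemma 2.2.2.** *Let the vertices of a sequence of polygons converge, and suppose that cancelling coincident vertices in pairs leaves a polygon. If neither $q$ nor $q'$ collides with another vertex, then $u[e_q]$ and $u[e_q]_{1/2}(q')$ converge to their counterparts on the limit polygon. The convergence is smooth on $\overline{\mathbb H}$ away from the limit positions of the vertices.*

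*Proof.* For a fixed small $\delta$, the maximum principle gives, in the coordinate at $q$,

$$\operatorname{Re}\sqrt{s/\zeta-1/\delta}\ \le\ u[e_q]\ \le\ \operatorname{Re}\sqrt{s/\zeta+1/\delta}\qquad\text{on }\mathbb H .$$

By reflection, subsequences therefore converge in the stated sense. A limit has charge one at $q$ and is bounded near the other limit positions. Its singularities at cancelled vertices are thus removable, and uniqueness identifies it. The coefficients converge by (2.4). ∎

### 2.3. The steps of the proof

*Step 1.* We identify the surfaces with pairs $u[c],v[c]$ whose Hopf differential is $-dt^2/t^2$ (§3).

*Step 2.* We maximize a quadratic form over the charges at the planar ends. The resulting function $W$ of the polygon attains its minimum (§4).

*Step 3.* The gradient of $W$ consists of the residues of the Hopf differential (§5).

*Step 4.* The one degenerate case left by Step 2 is not a minimum (§6).

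## 3. The geometry of harmonic pairs

### 3.1. The matrix $K$

For vertices $q,q'$ put

$$K_{qq'}=u[e_{q'}]_{1/2}(q)+v[e_{q'}]_{1/2}(q),\qquad K(c)=\langle Kc,c\rangle .$$

By (2.5) and Lemma 2.2.1, **$K$ is symmetric and its off-diagonal entries are positive.**

If $u$ is simple, then $(2u_t)^2$ is real on every edge and extends to a rational function. By (2.3),

$$(2u_\zeta)^2=\frac{s\,u_{-1/2}^2}{4\zeta^3}-\frac{u_{-1/2}u_{1/2}}{2\zeta^2}+\frac{s\,(u_{1/2}^2-6u_{-1/2}u_{3/2})}{4\zeta}+O(1). \tag{3.1}$$

The *Hopf differential* of a black function $u$ and a white function $v$ is $\Phi\,dt^2$, where

$$\Phi=(2u_t)^2+(2v_t)^2 .$$

The two colors have opposite signs $s$. Hence, for $u=u[c]$ and $v=v[c]$,

$$\Phi\,dt^2=\Big(-\frac{c_q\,(Kc)_q}{2\zeta^2}+O(\zeta^{-1})\Big)d\zeta^2\qquad\text{at }q. \tag{3.2}$$

The coefficient of the double pole does not depend on the coordinate. So $K(c)$ is unchanged when the pair is transported by $t\mapsto1/\bar t$. This map exchanges the colors, exchanges the charges at $C_1$ and $C_2$, and rescales the other charges by positive factors.

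### 3.2. From Weierstrass data to harmonic pairs

**Lemma 3.2.1.** *Translate a surface of type $\mathrm{DH}_{m,n}$ so that $u=v=0$ at $H_1$. Then $u=u[c]$ and $v=v[c]$ on $\mathbb H$, where $c$ is positive at the ends, $c$ vanishes at the $H_k$, and $(Kc)_{P_j}=0$ for all $j$. In particular $u,v>0$ on $\mathbb H$. At $H_k$,*

$$u_{1/2}=v_{1/2}=:\alpha_k>0,\qquad \big|\operatorname{Res}_{t=a_k}G^{-2s_k}\big|=a_k^2\alpha_k^2 .$$

*Proof.* The involutions $(t,G)\mapsto(\bar t,\bar G)$ and $(t,G)\mapsto(\bar t,-\bar G)$ of $\mathcal R$ fix the black and the white edges respectively. Both fix $H_1$. By (2.2) they act as $(u,v)\mapsto(u,-v)$ and $(u,v)\mapsto(-u,v)$. So $u$ is black and $v$ is white. By (2.1) both are simple, with nonzero charges exactly at the ends.

To find the signs, put $x=\log|t|$. Along an edge,

$$\frac{d}{dx}(u+iv)=\frac{\bar G}{|G|}\cdot\frac{|G|^{-1}-|G|}{2}. \tag{3.3}$$

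From (2.1) we read off:

| edge | $\bar G/\lvert G\rvert$ | limits of $\lvert G\rvert$, in order of increasing $x$ |
|---|---|---|
| $(a_N,\infty)$ | $1$ | $0,\ 0$ |
| $(0,a_1)$ | $-i$ | $0,\ 0$ |
| black, $t<0$ | $-1$ | $0,\ \infty$ |
| white, $t<0$ | $i$ | $\infty,\ 0$ |

In each case, the function living on the edge tends to $+\infty$ at every endpoint that is an end. So all charges at the ends are positive.

Finally, (2.2) gives $\Phi=-1/t^2$. By (3.1), the absence of triple poles makes the charges of $u$ and $v$ equal. The absence of a double pole at $P_j$ gives $(Kc)_{P_j}=0$. The absence of a simple pole at $H_k$ makes the positive numbers $u_{1/2}$ and $v_{1/2}$ equal. The last formula follows from (3.1) and $(2u_t)^2=(G^{-1}-G)^2/(4t^2)$. ∎

### 3.3. From harmonic pairs to Weierstrass data

**Lemma 3.3.1.** *On a symmetric polygon let $c$ be positive at the ends and zero at the $H_k$. If $u=u[c]$ and $v=v[c]$ satisfy $\Phi=-1/t^2$, then $(u,v,\log|t|)$ extends to a surface of type $\mathrm{DH}_{m,n}$.*

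*Proof.* The surface $\mathcal R$ consists of four copies of $\mathbb H$, permuted by the reflections in the black and the white edges. Even and odd reflection extend $u$ and $v$ to single-valued harmonic functions on $\mathcal R$ minus the ends.

Put $G=-2t\,(u-iv)_t$. The hypothesis says that $G^{-1}=2t\,(u+iv)_t$. So (2.2) holds, and $G^2$ is a rational function with zeros and poles only at vertices.

At each vertex the leading coefficients of $u$ and $v$ have a common positive value $\alpha$; at $H_k$ this follows from (3.1) and Lemma 2.2.1. If the black edge is on the right, then

$$u+iv\sim\alpha\zeta^{1/2}\ \text{ at }H_k,\qquad u-iv\sim\alpha\zeta^{-1/2}\ \text{ at an end}.$$

If it is on the left, $u+iv$ and $u-iv$ change roles, up to constant factors. Hence $G$ has exponent $s_k/2$ at $H_k$, exponent $-3s_j/2$ at $P_j$, and exponent $1/2$ at $0$. This is (2.1). The constant $\rho$ is positive because, along $(a_N,\infty)$, the function $G$ is real and $u\to+\infty$. ∎

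### 3.4. Holomorphic test functions

Let $f^2$ be a real rational function whose zeros and poles are exactly the vertices, whose poles are simple, and which is positive on black edges and negative on white ones. Choose a root $f$ on $\mathbb H$ and put $d_q=\lim_{t\to q}r^{1/2}|f|$.

**Lemma 3.4.1.** *We have $(Kd)_q\ge0$ at every vertex, with strict inequality at the zeros of $f$. Suppose further that $q_0,q_1,q_2,q_3$ are consecutive vertices, that the first three are finite, and that $q_1,q_2$ are poles. Then, with $E$ the edge $q_2q_3$,*

$$(Kd)_{q_1}\ \ge\ \frac2\pi\int_E|f(t)|\,\frac{|q_0-q_1|^{1/2}}{|t-q_1|^{3/2}\,|t-q_0|^{1/2}}\,|dt|. \tag{3.4}$$

*Proof.* At a zero, the claim follows from the positivity of the off-diagonal entries of $K$.

The functions $\operatorname{Re}f$ and $\operatorname{Im}f$ are simple, black and white respectively, with charges $\pm d_q$. By Lemma 2.2.1,

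$$u[d]\ge|\operatorname{Re}f|,\qquad v[d]\ge|\operatorname{Im}f| .$$

Given a pole $q$, choose signs so that $\tilde u=\pm\operatorname{Re}f$ and $\tilde v=\pm\operatorname{Im}f$ both have charge $+d_q$ at $q$. Their Hopf differential vanishes, so (3.1) gives $\tilde u_{1/2}(q)+\tilde v_{1/2}(q)=0$. Therefore

$$(Kd)_q=(u[d]-\tilde u)_{1/2}(q)+(v[d]-\tilde v)_{1/2}(q).$$

Both differences are nonnegative functions with no charge at $q$. So both terms are nonnegative.

For (3.4), take $q=q_1$. After a translation, a reflection and an exchange of colors, we may assume that $q_1=0<q_0$ and that $(0,q_0)$ is black. Passing the two poles $q_1,q_2$ changes $\arg f$ by $\pi$. Hence $\tilde u=-|f|$ on $E$, and $\psi=u[d]-\tilde u$ is at least $2|f|$ there.

The map $\eta=\sqrt{t/(q_0-t)}$ takes $\mathbb H$ to the first quadrant and $(0,q_0)$ to the positive real axis. By reflection $\psi$ becomes a nonnegative harmonic function on $\operatorname{Re}\eta>0$, so it dominates the Poisson integral of its boundary values. Dividing by $\eta>0$ and letting $\eta\to0$ gives

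$$\sqrt{q_0}\;\psi_{1/2}(0)\ \ge\ \frac2\pi\int_E\psi\,|d(1/\eta)|=\frac{q_0}\pi\int_E\frac{\psi\,|dt|}{|t|^{3/2}|t-q_0|^{1/2}} .$$

This proves (3.4). ∎

## 4. The space of polygons

### 4.1. The function $W$

For any polygon define

$$W=\tfrac12\sup\{K(c):\ c_{C_1}=c_{C_2}=1,\ \ c_{H_k}=0\text{ for all }k\}\in(-\infty,\infty].$$

By §3.1, $W$ is invariant under $t\mapsto1/\bar t$. Let $K_P$ be the block of $K$ indexed by the $P_j$.

**Lemma 4.1.1.** *$W$ is finite exactly when $K_P$ is negative definite. In that case $W$ is smooth near the polygon, and the maximizer $c$ is unique, is positive at the ends, and satisfies $(Kc)_{P_j}=0$.*

*Proof.* The signs of the entries of $K$ give $K(|y|)\ge K(y)$ for every vector $y$. If $y\neq0$ is supported on the $P_j$ and $K(y)\ge0$, it follows that $K(e_{C_1}+e_{C_2}+\lambda|y|)\to\infty$ as $\lambda\to\infty$.

If $K_P$ is negative definite, the maximizer is the unique solution of the linear equations $(Kc)_{P_j}=0$, and it depends smoothly on the vertices. Uniqueness gives $c=|c|$. If $c_{P_j}$ were zero, then $(Kc)_{P_j}$ would be positive. ∎

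**Lemma 4.1.2.** *If $N<M$, there is a nonzero $d\ge0$, supported on the $P_j$, with $Kd\ge0$ and $(Kd)_{C_1}>0$. In particular $W=\infty$.*

*Proof.* Apply Lemma 3.4.1 to $f^2=t\prod(t-a_k)\big/\prod(t+b_j)$. This function vanishes at infinity because $N\le M-2$. ∎

### 4.2. A polygon on which $W$ is finite

**Lemma 4.2.1.** *If $N=M$ and $a_j=b_j=L^{j-m-1}$ with $L$ large, then $W<\infty$.*

*Proof.* First consider the polygon with vertices $-1,0,1,\infty$, and take $f^2=t/(t^2-1)$. This function maps $\mathbb H$ into the lower half-plane, so $\operatorname{Re}f$ and $\operatorname{Im}f$ have constant signs. Up to sign they are therefore $u[d]$ and $v[d]$. So $\Phi=0$, and (3.2) gives $(Kd)_{-1}=0$. Since $d_{-1}=d_1$, we get

$$K_{-1,-1}=-K_{-1,1}=:-\kappa<0 .$$

In general, fix $j$ and use the coordinate $t/b_j$. As $L\to\infty$, all vertices except $P_j$ and $H_j$ tend to $0$ or $\infty$, an odd number to each. The limit is the polygon just considered, possibly with its colors exchanged. By Lemma 2.2.2, $b_jK_{P_jP_j}\to-\kappa$.

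The limit of $\sqrt{b_j}\,u[e_{P_j}]$ vanishes at $0$ and $\infty$. Given $\varepsilon>0$, there is thus an $R$ such that, for large $L$, this function is less than $\varepsilon$ on the half-circles $|t|=R^{\pm1}b_j$. By the maximum principle the same bound holds outside the half-annulus between them. The same is true for $v$.

For $i\ne j$, apply (2.4) on the half-circle of radius $b_i/2$ about $P_i$. This gives $\sqrt{b_ib_j}\,K_{P_iP_j}\to0$. So the matrix $(\sqrt{b_ib_j}\,K_{P_iP_j})$ tends to $-\kappa I$, and Lemma 4.1.1 applies. ∎

### 4.3. Properness

**Lemma 4.3.1.** *On a symmetric polygon with $N\in\{M,M+2\}$ we have $2W\ge b_M$. If $M\ge3$, an upper bound for $W$ also bounds $a_N$ from above and all the gaps $b_{j+1}-b_j$ from below.*

*Proof.* Take

$$f^2=\frac{\prod(t-a_k)}{t\prod(t+b_j)},$$

where the middle factor $t-1$ of the numerator is taken three times if $N=M$. The poles are exactly the ends. Symmetry gives $\prod a_k=\prod b_j=1$, so $d_{C_1}=d_{C_2}=1$. By Lemma 3.4.1,

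$$2W\ge K(d)\ge d_q\,(Kd)_q\qquad\text{for every }q.$$

For $\tau>0$ we have

$$|f(-\tau)|^2=\frac{\prod(1+\tau/a_k)}{\tau\prod|1-\tau/b_j|}. \tag{4.1}$$

Apply (3.4) to $H_1,C_1,P_1,P_2$, reading $P_2=C_2$ and $b_2=\infty$ if $M=1$. On $(b_1,b_2)$, the right side of (4.1) can only decrease if we keep just one factor $1+\tau/a_1$ in the upper product and the factors with $j\le2$ in the lower one. Hence

$$2W\ \ge\ \frac2\pi\int_{b_1}^{b_2}\frac{d\tau}{\tau^2\sqrt{(\tau/b_1-1)(1-\tau/b_2)}}=\frac1{b_1}+\frac1{b_2}\ \ge\ b_M ,$$

where the integral is evaluated by substituting $1/\tau$.

Now let $M\ge3$ and let $W$ be bounded. The $b_j$ then lie in a fixed compact subset of $(0,\infty)$. Put $b_0=0$ and $\ell_j=b_{j+1}-b_j$, and let $\kappa$ denote positive constants depending only on $M$ and the bound. Since $1+\tau/a_1\ge\tau a_N$, formula (4.1) gives, for $1\le j\le m$,

$$d_{P_j}^2\ge\frac{\kappa\,a_N}{\ell_{j-1}\ell_j},\qquad |f(-\tau)|\ge\frac{\kappa}{\sqrt{(\tau-b_{j+1})(b_{j+2}-\tau)}}\quad\text{on }(b_{j+1},b_{j+2}).$$

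Applying (3.4) to $-b_{j-1},-b_j,-b_{j+1},-b_{j+2}$ gives $(Kd)_{P_j}\ge\kappa\sqrt{\ell_{j-1}}$. Therefore

$$2W\ge\kappa\sqrt{a_N/\ell_j}.$$

As $a_N\ge1$ and $\ell_j\le b_M$, this bounds both $a_N$ and $1/\ell_j$. Symmetry takes care of the remaining gaps. ∎

The hypothesis $M\ge3$ is what excludes the Horgan surface $\mathrm{DH}_{0,1}$, which is known not to exist [W].

Let $\Delta$ be the space of symmetric polygons with given $M$ and $N$. Enlarge it to $\overline\Delta$ by allowing $0<a_1\le\dots\le a_N$. Define $W$ on $\overline\Delta$ by cancelling coincident $H_k$ in pairs. By Lemma 2.2.2, the entries of $K$ indexed by ends are continuous on $\overline\Delta$. So $W$ is lower semicontinuous, and it is continuous on the open set where it is finite.

**Proposition 4.3.2.** *Let $n=m\ge0$ or $n=m+1\ge2$. Then $W$ attains a finite positive minimum on $\overline\Delta$. A minimum point lies in $\Delta$, unless $n=m+1$ and its only coincidence is $a_n=a_{n+1}=a_{n+2}=1$.*

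*Proof.* By Lemma 4.2.1, $W$ is finite somewhere; if $n=m+1$, count the middle vertex three times.

Where $W$ is finite, at least $M$ of the $H_k$ survive cancellation, by Lemma 4.1.2. A coincidence away from $t=1$ occurs twice, by symmetry, and removes at least four vertices. The multiplicity at $t=1$ is odd. So the stated coincidence is the only possible one.

Lemma 4.3.1 now shows that $W$ is positive and that its sublevel sets are compact. (For $m=n=0$ the space is a point.) ∎

## 5. The gradient of $W$

**Lemma 5.1.** *Let $W<\infty$, and let $\Phi$ belong to the maximizer $c$. If $q$ is one of the $H_k$ or $P_j$, then*

$$\frac{\partial W}{\partial q}=-\operatorname{Res}_q\Phi .$$

*Proof.* Since $c$ is a critical point of $K$ under the constraints, we may differentiate with $c$ held fixed. Let $u=u[c]$. Then $\dot u=\partial u/\partial q$ is a black function. By (2.3), its coefficients are $\partial_q(u_\nu)$ at the other vertices and

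$$\partial_q(u_\nu)-s(\nu+1)u_{\nu+1}$$

at $q$. Formula (2.5) for $\dot u$ and $u$, followed by (3.1), gives

$$\frac12\,\partial_q\sum_{q'}c_{q'}\,u_{1/2}(q')=s\sum_\nu\nu(\nu+1)\,u_{\nu+1}(q)\,u_{-\nu}(q)=-\operatorname{Res}_q(2u_t)^2 .$$

Add the same identity for $v[c]$. ∎

**Corollary 5.2.** *If $N\in\{M,M+2\}$, every critical point of $W$ on $\Delta$ yields a surface of type $\mathrm{DH}_{m,n}$.*

*Proof.* In the coordinates $\log a_k,\log b_j$ on the space of all polygons, inversion is an orthogonal involution that preserves $W$ and has fixed set $\Delta$. The gradient of $W$ at a point of $\Delta$ is therefore tangent to $\Delta$. So at a critical point the whole gradient vanishes.

By (3.2) and Lemmas 4.1.1 and 5.1, $\Phi\,dt^2$ then has poles only at $0$ and $\infty$, of order at most two. Hence $\Phi=-\lambda/t^2$. By (3.2), $4\lambda=K(c)=2W$, which is positive by Lemma 4.3.1. Apply Lemma 3.3.1 to $c/\sqrt\lambda$. ∎

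On a symmetric polygon, uniqueness of the maximizer also gives

$$v(t)=u(1/\bar t). \tag{5.1}$$

## 6. Regeneration

**Lemma 6.1.** *The exceptional case of Proposition 4.3.2 does not occur.*

*Proof.* Use the coordinate $z=\log t$, and move the three coincident vertices to $z=-\varepsilon,0,\varepsilon$. Then $W(\varepsilon)$ is continuous at $0$ and smooth for small $\varepsilon>0$. We show that it decreases.

Assume that $(0,\varepsilon)$ is black; otherwise exchange $u$ and $v$. For the maximizing pair, reflection gives

$$2u_z=\frac{\psi_\varepsilon(z)}{\sqrt{z(\varepsilon^2-z^2)}},$$

where $\psi_\varepsilon$ is holomorphic on a fixed closed disk about $0$ and real on the real axis. By Lemma 2.2.2, $\psi_\varepsilon\to\psi_0$ uniformly on the boundary circle, hence on the disk. The limit has a simple zero at $0$, because $u_{1/2}>0$ there.

Since $u$ vanishes at $0$ and at $\varepsilon$,

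$$\int_0^1\psi_\varepsilon(\varepsilon x)\,\frac{dx}{\sqrt{x(1-x^2)}}=0 .$$

Let $\gamma\in(0,1)$ be the mean of $x$ for this weight. Taylor's formula then gives $\psi_\varepsilon(\varepsilon x)/\varepsilon\to\psi_0'(0)(x-\gamma)$.

By (5.1), the Hopf differential near $0$ is

$$\frac{\psi_\varepsilon(z)^2-\psi_\varepsilon(-z)^2}{z(\varepsilon^2-z^2)}\,dz^2 .$$

The two moving vertices contribute equally to $W'(\varepsilon)$. So Lemma 5.1 gives

$$W'(\varepsilon)=\frac{\psi_\varepsilon(\varepsilon)^2-\psi_\varepsilon(-\varepsilon)^2}{\varepsilon^2}\longrightarrow-4\gamma\,\psi_0'(0)^2<0 .\qquad∎$$

*Proofs of Theorem A and Theorem B(i).* Proposition 4.3.2, Lemma 6.1 and Corollary 5.2 produce the surfaces; for Theorem A take $m=n=(g-1)/2$. They are invariant under the reflections in $u=0$ and $v=0$. By (5.1) they are also invariant under the half-turn $(u,v,x_3)\mapsto(v,u,-x_3)$. These maps generate a group of order eight.

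There are no other symmetries. Any symmetry permutes the planar ends, so after composing with the half-turn we may assume that it preserves $x_3$. It then fixes the image of $H_1$, the only point at that height with vertical normal. Only one sheet passes through this point, since $u+v>0$ on $\overline{\mathbb H}$ away from the vertices.

As $G$ has a simple zero at $H_1$, that sheet is a graph whose Hessian has one positive and one negative eigenvalue. Only four orthogonal maps of the plane preserve such a form. ∎

## 7. Nonexistence

### 7.1. The case $n<m$

*Proof of Theorem B(ii).* Suppose the surface exists. Take $c$ from Lemma 3.2.1 and $d$ from Lemma 4.1.2. Then

$$0=\langle Kc,d\rangle=\langle c,Kd\rangle>0,$$

a contradiction. ∎

### 7.2. The case of large $n$

Fix a surface of type $\mathrm{DH}_{m,n}$, with $u,v,c,\alpha_k$ as in Lemma 3.2.1. We show that positivity keeps the handles from being small, while the period conditions confine them to a bounded amount of height.

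**Lemma 7.2.1.** *For each $k$,*

$$\alpha_k^2=c_{C_2}^2+\frac{16}{\pi^2}\iint_{\xi<a_k<\tau}\frac{u(\xi)u(\tau)+v(\xi)v(\tau)}{(\tau-\xi)^3}\,d\xi\,d\tau .$$

*Proof.* The positive harmonic function $u$ is the Poisson integral of its boundary values, because its growth $O(r^{-1/2})$ excludes point masses at the vertices. Thus

$$2u_t=\frac1{\pi i}\int_{\mathbb R}\frac{u(\xi)\,d\xi}{(\xi-t)^2}=F_-+F_+,$$

where $F_-$ and $F_+$ are the integrals over $\xi<a_k$ and $\xi>a_k$.

The two supports are separated by a white edge adjacent to $a_k$ and a white edge adjacent to $\infty$. Choose a round disk $D$ in the Riemann sphere whose boundary crosses these two edges, and which contains the support for $F_+$ but not that for $F_-$.

Each form $F_\pm^2\,dt$ is holomorphic on one side of $\partial D$, so its integral over $\partial D$ vanishes. Also, $(t-\xi)^{-2}(t-\tau)^{-2}$ has residue $-2(\tau-\xi)^{-3}$ at $\tau$. Therefore

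$$\sum_{q\in D}\operatorname{Res}_q\big((2u_t)^2dt\big)=\frac1{\pi i}\oint_{\partial D}F_-F_+\,dt=\frac4{\pi^2}\iint_{\xi<a_k<\tau}\frac{u(\xi)u(\tau)}{(\tau-\xi)^3}\,d\xi\,d\tau .$$

Add the same formula for $v$, which reads $0=0$ if $k=N$.

- Each $H_l$ with $l>k$ lies in both disks and contributes $\operatorname{Res}_{H_l}\Phi=0$.
- The vertex $H_k$ lies only in the disk of the function living to its right. It contributes $\alpha_k^2/4$.
- The vertex $\infty$ lies only in the disk of $u$. There $(2u_t)^2\sim c_{C_2}^2/(4t)$, so it contributes $-c_{C_2}^2/4$.

No other vertex lies in either disk. ∎

From now on $B$ denotes positive constants that **depend only on $m$**. Put

$$z=\log t=x+iy,\qquad h_k=\log a_k,\qquad p_j=\log b_j,\qquad \beta_k=a_k\alpha_k^2,\qquad \mu(x)=|G(ie^x)| .$$

By Lemma 3.2.1, $\beta_k$ is the absolute value of the residue of $G^{-2s_k}$ at $h_k$ in the coordinate $z$. It is unchanged by rescaling $t$, and Lemma 7.2.1 holds in any such rescaled coordinate. Moreover $\beta_{N+1-k}=\beta_k$, since (2.1) gives $|G(1/\bar t)|=|G(t)|$.

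**Lemma 7.2.2.**

(a) *If $|x-p_j|\ge2$ for all $j$, then $|(\log\mu)'(x)|\ge1/3$.*

(b) *If $I$ is an interval of length one and $x\in I$, then*

$$\int_I|G(e^\xi)|^{\pm1}\,d\xi\le B\mu(x)^{\pm1},\qquad \sum_{h_k\in I,\ s_k=\pm1}\beta_k\le B\mu(x)^{\mp2}.$$

*Proof.* (a) By (2.1),

$$(\log\mu)'=\frac12+\frac12\sum_k\frac{s_k}{1+e^{2(h_k-x)}}-\frac32\sum_j\frac{s_j}{1+e^{2(p_j-x)}} .$$

Both sums alternate and have decreasing terms. The first lies in $[0,1]$. Splitting the second into the terms with $p_j<x$ and $p_j>x$ shows that it is within $2e^{-4}$ of $0$ or of $1$. So $|(\log\mu)'|\ge\frac12-3e^{-4}>\frac13$.

(b) Rescale $t$ so that $x=0$. Write $G^2=RS$, where $R=\prod(t-a_k)^{s_k}$. The function $S$ is a constant times $3M+1$ factors $(t+b)^{\pm1}$ with $b\ge0$. Hence $B^{-1}\le|S(t)/S(i)|\le B$ for $t\in[1/e,e]$.

The zeros and poles of $R$ interlace, so each of $T=R$ and $T=-1/R$ maps $\mathbb H$ into itself. Partial fractions give

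$$\sum_{\text{finite poles }a}\frac{|\operatorname{Res}_aT|}{1+a^2}\le\operatorname{Im}T(i)\le|T(i)| .$$

The harmonic function $\operatorname{Re}\sqrt{-iT}$ is at least $\sqrt{|T|/2}$, and it dominates the Poisson integral of its boundary values. Thus

$$\frac1\pi\int_{\mathbb R}\frac{|T(\tau)|^{1/2}}{1+\tau^2}\,d\tau\le\sqrt2\,|T(i)|^{1/2}.$$

These two estimates and the bound on $S$ prove (b). ∎

**Lemma 7.2.3.** *The points $h_k$ and $p_j$ can be covered by $B$ intervals of length one.*

*Proof.* Let $J=[h_k,h_l]$ have length at least one. Since $u=v=0$ at every $H_k$, formula (3.3), applied edge by edge, gives

$$\int_J|G|\,dx=\int_J|G|^{-1}dx .$$

Both integrals are at least $|J|$, because $|G|+|G|^{-1}\ge2$. Cover $J$ by at most $2|J|$ unit subintervals. Lemma 7.2.2(b) then shows that $\max_J\mu$ and $\max_J\mu^{-1}$ are both at least $1/B$. By continuity, $J$ contains a point where $|\log\mu|\le B_0$, with $B_0$ depending only on $m$.

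Consider the set

$$Z=\{|\log\mu|\le B_0\}\cup\bigcup_j\,[p_j-2,\,p_j+2].$$

By Lemma 7.2.2(a), it is a union of at most $2M+1$ intervals of length at most $B$. In each component of its complement, any two $h_k$ are less than one apart, by the first paragraph. ∎

**Lemma 7.2.4.** *We have $\beta_k\ge1/B$ for all $k$.*

*Proof.* By Lemma 7.2.3, there are points $x_-<h_k<x_+$ within distance $B$ of $h_k$ and at distance at least $2$ from every $h_l$ and $p_j$.

With $w=\log G$ on the strip $0<y<\pi$, formula (2.2) reads

$$2u_z=-\sinh w,\qquad 2v_z=-i\cosh w .$$

At $z_\pm=x_\pm+i\pi/2$ we have $|w'|\ge1/3$, by Lemma 7.2.2(a). Since $|\sinh w|+|\cosh w|\ge1$, it follows that $|2u_z|+|2u_{zz}|\ge1/3$ at $z_\pm$, and likewise for $v$.

For a positive harmonic function on a disk of radius $\pi/2$, the first and second derivatives at the center are bounded by an absolute constant times the value there. So $u(z_\pm)$ and $v(z_\pm)$ are at least $1/B$.

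Consider the three unit intervals on the boundary of the strip centered at $x_-$, $x_+$ and $x_++i\pi$. Each lies in one edge, at distance at least $3/2$ from its endpoints. The function living on that edge reflects evenly across it. By Harnack's inequality it is at least $1/B$ on the interval.

Two of the three intervals have the same color. Suppose first that one of these two is centered at $x_+$. Rescale $t$ so that $a_k=1$. In the coordinate $t$, the two intervals lie in $[-B,B]$, on opposite sides of $1$, and have length at least $1/B$. The integrand in Lemma 7.2.1 is nonnegative everywhere and at least $1/B$ on their product. Hence $\beta_k=\alpha_k^2\ge1/B$.

In the remaining case the two intervals are centered at $x_-$ and $x_++i\pi$. The reflection $z\mapsto-\bar z$ turns this into the first case for the index $N+1-k$, and $\beta_{N+1-k}=\beta_k$. ∎

*Proof of Theorem B(iii).* Suppose a unit interval contains $N_+$ points $h_k$ of odd index and $N_-$ of even index. Multiply the two bounds for sums in Lemma 7.2.2(b), so that $\mu$ cancels. Lemma 7.2.4 then gives $N_+N_-\le B$. Since $|N_+-N_-|\le1$, the interval contains at most $B$ of the $h_k$. By Lemma 7.2.3, $2n+1$ is bounded by a constant depending only on $m$. ∎
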